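# One Parameter Automorphism Groups of Finite von Neumann Algebras: Differentiable Projections and Lin's Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the norm continuous elements of any one parameter automorphism group of a factor of type II₁ form a C\*-algebra of real rank zero. This answers the question of Katayama and Takesaki whether that algebra contains a non-trivial projection. The result comes from an estimate with an absolute constant: every self-adjoint $x$ in the domain of the generator $\delta$ lies within $\varepsilon$, in norm, of an element annihilated by a perturbation $\delta+i[h,\cdot\,]$ with $\|h\|\le C\|\delta(x)\|/\varepsilon$. On matrix algebras this is Lin's theorem on almost commuting matrices, with the optimal exponent of Kachkovskiy and Safarov. Our argument is variational and uses neither theorem, so it also gives a new proof of both.

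**Contents**

§0. Introduction.
§1. The main theorem and simple examples.
§2. Stable elements.
§3. Approximate null vectors.
§4. The logarithmic lower bound.
§5. The velocity operator.
§6. Concluding remark.

## §0. Introduction.

This article takes up the question with which Katayama and Takesaki close their series on outer actions, [KtT, §6]. Let $\alpha$ be a flow, i.e., a σ-weakly continuous one parameter automorphism group, on a von Neumann algebra $\mathcal M$. Let $\delta$ be its generator and set
$$A=\{x\in\mathcal M:\lim_{t\to0}\|\alpha_t(x)-x\|=0\}.$$
They ask whether $A$ has a non-trivial projection when $\mathcal M$ is the approximately finite dimensional factor $\mathcal R_0$ of type II₁. Their aim is localization. Such a projection can be made differentiable, and a bounded perturbation of $\delta$ then leaves it fixed. For an ergodic flow on an abelian algebra no such projection exists. For the linear flows on an irrational rotation algebra one has the projections of Rieffel, [Rf].

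We prove that, for finite $\mathcal M$, the algebra $A$ has real rank zero if and only if $\alpha$ is trivial on the center. In particular this holds for every flow on every factor of type II₁. More precisely, for self-adjoint $x\in D(\delta)$ and $\varepsilon>0$ we find self-adjoint $x'$ and $h$ with
$$\|x-x'\|\le\varepsilon,\qquad \|h\|\le C\,\frac{\|\delta(x)\|}{\varepsilon},\qquad \delta(x')+i[h,x']=0,\tag{0.1}$$
where $C$ is an absolute constant. Thus a flow can be localized at any prescribed place, at a cost of the best possible order.

The cocycle conjugacy classification of flows on $\mathcal R_0$ with full Connes spectrum was recently completed by Houdayer and Marrakchi, [HM], following Kawahigashi, [Kw], and Masuda and Tomatsu, [MT]. Their cocycles are only strongly continuous, and such cocycles do not preserve $A$. On the type III side, Longo, van Luijk, Stottmeister and Wilming, [LLSW], proved an order version of Connes–Størmer transitivity by using strongly convergent products of smooth unitaries. It is plausible that their method, combined with [HM], gives the bare existence of a differentiable projection when the Connes spectrum is full. It does not control the position of the projection in norm, which is what real rank zero requires.

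The closest predecessor of (0.1) is the theorem of Lin, [Ln], see also [FrR], that almost commuting self-adjoint matrices are near commuting ones. Kachkovskiy and Safarov, [KcS], obtained the optimal estimate, which amounts to (0.1) for a bounded inner derivation of a finite von Neumann algebra. Bratteli and Kishimoto, [BrK], introduced the qualitative form of (0.1) for flows on C\*-algebras, under the name Condition F0. They deduced it from Lin's theorem for inner perturbations of AF flows, and showed that it can fail for other flows on AF algebras. These proofs use a Hamiltonian inside the algebra or inside invariant finite dimensional subalgebras. A general flow has neither.

Our method is suggested by the Peierls instability, [Prl], see also [KnL]: a one dimensional metal lowers its energy by a distortion which opens a spectral gap. In §2 we distort $x$ by maximizing a trace functional, using the variational principle of Borwein and Preiss, [BwP]. The second order condition at the maximum is an operator inequality on $L^2(\mathcal M)$. The rest of the paper shows that this inequality forces a gap of definite size. If there is no gap, we build test vectors (§3), one of which makes a term of the second variation logarithmically large (§4). That term can only be cancelled by a flow of spectrum through the origin. In §5 we show that the upward and downward flows balance, and that coupling them violates the inequality.

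We refer to [BrR] for flows and derivations, to [KR] for finite von Neumann algebras, and to [BP] for real rank zero.

## §1. The Main Theorem and Simple Examples.

**Statement of the Results:** We write $x_t=\alpha_t(x)$. An element $x$ belongs to $D(\delta)$ if and only if $t\mapsto x_t$ is Lipschitz in norm, and then $\|\delta(x)\|$ is the Lipschitz constant. Hence $D(\delta)$ is a norm dense \*-subalgebra of $A$. If $\varphi'(\lambda)=\int e^{is\lambda}dm(s)$ for a finite measure $m$, then for self-adjoint $x\in D(\delta)$ we have
$$\varphi(x)\in D(\delta),\qquad\|\delta(\varphi(x))\|\le\|m\|\,\|\delta(x)\|,\tag{1.1}$$
because $\delta(e^{isx})=i\int_0^se^{irx}\delta(x)e^{i(s-r)x}dr$. The same formula shows that $\delta(\varphi(x))\in A$ if $\delta(x)\in A$. This applies whenever $\varphi'$ is smooth and either periodic or compactly supported.

**Theorem 1.1 (Lin's Theorem for Flows).** *There is an absolute constant $C$ such that the following conditions are equivalent for every flow $\alpha$ on a finite von Neumann algebra $\mathcal M$:*

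a) *$\alpha$ fixes the center of $\mathcal M$ pointwise;*

b) *$A$ has real rank zero, i.e., its self-adjoint elements of finite spectrum are norm dense among all its self-adjoint elements;*

c) *for every self-adjoint $x\in D(\delta)$ and $\varepsilon>0$, there are a self-adjoint $x'\in D(\delta)$ of finite spectrum and a self-adjoint $h\in A$ satisfying* (0.1).

*Proof of* c) ⇒ b) ⇒ a). The first implication follows from the density of $D(\delta)$ in $A$.

Assume b). A projection $p\in A$ is equivalent to $p_t$ for small $t$, so its central support is invariant. Let $z\in A$ be positive and central. The algebra $\overline{zAz}$ has an approximate unit of projections, [BP, Theorem 2.6]. The support of $z$ is the supremum of their central supports, hence invariant. Applying this to all $(z-\lambda)_+$, we see that $z$ is invariant. Such elements generate the center. ♡

The implication a) ⇒ c) occupies §§2–5. We first draw its consequences.

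**Corollary 1.2 (Differentiable Projections).** *There is an absolute constant $C'$ such that the following statements hold whenever $\alpha$ fixes the center of the finite algebra $\mathcal M$ pointwise.*

i) *For self-adjoint $x\in D(\delta)$ and $a<b$, there is a projection $q\in D(\delta)$ with*
$$1_{[b,\infty)}(x)\le q\le1_{(a,\infty)}(x),\qquad\|\delta(q)\|\le C'\,\frac{\|\delta(x)\|}{b-a}.$$

ii) *For every projection $p\in\mathcal M$ and $t>0$, there is a projection $q\in D(\delta)$ with*
$$\|\delta(q)\|\le 3C'/t,\qquad\|p-q\|_2\le21\sup_{0\le s\le t}\|p_s-p\|_2$$
*relative to every normal tracial state.*

*In particular, in a factor of type II₁ the projections of $A$ are strongly dense among all projections, and the question of* [KtT] *has an affirmative answer.*

*Proof.* i) We may assume $a=-2$ and $b=2$. Take $x',h$ as in (0.1) with $\varepsilon=1/16$, and put $q_0=1_{(0,\infty)}(x')$ and $f=1_{(0,\infty)}(x)$. Since $q_0$ is a polynomial in $x'$, we have $\|\delta(q_0)\|\le2\|h\|$. With $f_1=1_{[1,\infty)}(x)$, the identity
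$$f_1(1-q_0)=\int_0^\infty e^{-rx}f_1(x-x')(1-q_0)e^{rx'}dr$$
gives $\|f_1(1-q_0)\|\le\varepsilon$. Likewise $\|1_{(-\infty,-1]}(x)q_0\|\le\varepsilon$.

Choose a smooth $0\le\rho\le1$ equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. Set
$$z=\rho(x)q_0\rho(x)+(1-\rho(x)^2)f.$$
Since $\|(1-\rho(x))(q_0-f)\|\le2\varepsilon$, we get $\|z-q_0\|\le1/4$. Thus $q=1_{(1/2,\infty)}(z)$ is a fixed smooth function of $z$, and (1.1) bounds $\delta(z)$ and $\delta(q)$ as required. Finally, $z$ acts as $1$ on the range of $1_{[2,\infty)}(x)$ and as $0$ on that of $1_{(-\infty,-2]}(x)$.

ii) Put $x=t^{-1}\int_0^tp_s\,ds$ and $\omega=\|x-p\|_2$. Then $\|\delta(x)\|\le1/t$ and $\|x-x^2\|_2\le3\omega$. Apply i) with $a=1/3$ and $b=2/3$, and let $f=1_{(1/2,\infty)}(x)$. We have $|f-x|\le2(x-x^2)$, and $q-f$ is a contraction supported by $1_{(1/3,2/3)}(x)\le\frac92(x-x^2)$. Hence $\|p-q\|_2\le21\omega$. ♡

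**Inner Flows:** Let $\delta=i[H,\cdot\,]$ on a matrix algebra, and take $\varepsilon=\|[H,x]\|^{1/2}$. Then $x'$ and $H+h$ commute, and they differ from $x$ and $H$ by $O(\|[H,x]\|^{1/2})$. This is the estimate of [KcS]. Multiples of two non-commuting $2\times2$ matrices show that the bound on $h$ in (0.1) is optimal up to the constant.

**Dual Flows:** Let $\theta$ be an aperiodic automorphism of a factor $\mathcal N$ of type II₁, and let $\alpha$ be the dual action on $\mathcal M=\mathcal N\rtimes_\theta\mathbb Z$. By Fejér's theorem, $A$ is the C\*-crossed product of $\mathcal N$ by $\theta$. This C\*-algebra therefore has real rank zero, for every such $\mathcal N$ and $\theta$.

**An Infinite Factor:** Finiteness cannot be dropped. Let $\mathcal M=\mathcal L(L^2(\mathbb R))$ and $\alpha_t=\mathrm{Ad}\,e^{itH}$ with $H=-i\,d/ds$. Let $\mathcal J$ consist of those $a\in A$ for which $a\varphi(H)$ and $\varphi(H)a$ are compact for all $\varphi\in C_c(\mathbb R)$. Approximation by elements of compact Arveson spectrum shows that $\mathcal J$ is an ideal of $A$, and that it commutes with $P=1_{[0,\infty)}(H)$ modulo compact operators.

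Let $x$ be multiplication by a smooth real function equal to $0$ for $s\le0$ and to $1$ for $s\ge1$. Then $x$ is a projection modulo $\mathcal J$. If $A$ had real rank zero, there would be a projection $p\in x+\mathcal J$, [BP, Theorem 3.14]. The operators $P\exp(2\pi i((1-r)x+rp))P$, $0\le r\le1$, would form a path of Fredholm operators on the range of $P$. This path joins a Wiener–Hopf operator of non-zero index to the identity, which is impossible.

## §2. Stable Elements.

From now on $\mathcal M$ is finite and $\alpha$ fixes its center pointwise. Then $\mathcal M$ is a direct sum of invariant σ-finite algebras. Since all our constants are absolute, we may assume that $\mathcal M$ has a faithful normal tracial state $\tau$. It is invariant, by the uniqueness of the center valued trace.

Let $U_t$ be the unitary extension of $\alpha_t$ to $L^2(\mathcal M)$, and denote its skew-adjoint generator again by $\delta$. Put
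$$G=(1-\delta^2)^{-1}=\tfrac12\int e^{-|t|}U_t\,dt.$$
This is a self-adjoint contraction of $L^2(\mathcal M)$ with dense range, and also a contraction of $\mathcal M$. For $a\in\mathcal M$, and for $a\in D(\delta)$ in the last inequality, we have
$$\|\delta Ga\|\le\|a\|,\qquad\delta^2Ga=Ga-a,\qquad\|Ga-a\|\le\|\delta a\|.\tag{2.1}$$
For $0<T<1/4$ set
$$F(\lambda)=\arctan(\lambda/T),\qquad\chi(\lambda,\mu)=\frac{F(\lambda)-F(\mu)}{\lambda-\mu}=\int_0^1F'(r\lambda+(1-r)\mu)\,dr.$$
Then
$$\frac{T}{T^2+\lambda^2+\mu^2}\le\chi(\lambda,\mu)\le\frac1T.\tag{2.2}$$
Given a self-adjoint $y\in\mathcal M$, we denote by $X$ and $Y$ the commuting operators $X\xi=y\xi$ and $Y\xi=\xi y$ on $L^2(\mathcal M)$.

**Definition 2.1.** A self-adjoint element $y\in\mathcal M$ is *$T$-stable* if $\delta^j(y)\in\mathcal M$ and $\|\delta^j(y)\|\le10$ for $1\le j\le4$, and
$$G\,\chi(X,Y)\,G\le6.$$

**Theorem 2.2 (Spectral Gap).** *There is an absolute constant $0<T_0<1/4$ such that $1_{[-T,T]}(y)=0$ whenever $T\le T_0$ and $y$ is $T$-stable.*

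We prove this in §§3–5. Here we produce stable elements and deduce Theorem 1.1.

**Lemma 2.3.** *Let $x\in D(\delta)$ be self-adjoint with $\|\delta(x)\|\le1$, and let $0<T<1/4$. There is a self-adjoint $y$ with $\|y-x\|\le4$ such that $y-n$ is $T$-stable for every $n\in\mathbb Z$.*

*Proof.* Define $W$ by
$$W''(\lambda)=\sum_{n\in\mathbb Z}F'(\lambda-n)-\pi,\qquad W(0)=W'(0)=0.$$
The sum is even and has integral $\pi$ over a period. Hence $W$ is smooth, even and $1$-periodic. On $[0,1/2]$ the function $W'$ is a difference of two functions with values in $[0,\pi/2]$, so $|W'|\le\pi/2$. The divided difference $\tilde\chi$ of $W'$ satisfies
$$\tilde\chi(\lambda,\mu)\ge\chi(\lambda-n,\mu-n)-\pi,\qquad n\in\mathbb Z.\tag{2.3}$$
For self-adjoint $y,a\in\mathcal M$, the first two derivatives of $\tau(W(y+sa))$ at $s=0$ are $\tau(W'(y)a)$ and $\langle\tilde\chi(X,Y)a,a\rangle$. This follows by polynomial approximation.

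On the closed bounded convex set $\mathcal C=\{Gb:b=b^*\in\mathcal M,\ \|b\|\le2\}$ of $L^2(\mathcal M)$, consider the bounded continuous function
$$\Phi(z)=\tau\big(W(G^2x+Gz)\big)-\tfrac12\|z\|_2^2.$$
We apply the argument of [BwP]. Starting from $\Phi_0=\Phi$, choose $z_n\in\mathcal C$ with $\Phi_{n-1}(z_n)\ge\sup\Phi_{n-1}-8^{-n}$, and put $\Phi_n=\Phi_{n-1}-2^{-n-1}\|\cdot-z_n\|_2^2$. Then
$$\sup\Phi_{n-1}-2\cdot8^{-n}\le\Phi_n(z_{n+1})\le\sup\Phi_{n-1}-2^{-n-1}\|z_{n+1}-z_n\|_2^2.$$
Thus $z_n$ converges to some $z\in\mathcal C$, and $z$ maximizes the uniform limit of the $\Phi_n$. Up to an additive constant this limit is
$$\Psi=\Phi-\tfrac12\|\cdot-z_0\|_2^2,\qquad z_0=\sum_{n\ge1}2^{-n}z_n\in\mathcal C.$$

Put $y=G^2x+Gz$ and $z'=\frac12(GW'(y)+z_0)\in\mathcal C$. The derivative of $\Psi$ at $z$ in the direction $z'-z$ is $2\|z'-z\|_2^2$, so $z=z'$. Therefore $z=Gb$ with $\|b\|\le\pi/4+1<2$. Since $y=G^2(x+b)$, (2.1) gives $\|y-x\|\le4$ and $\|\delta^j(y)\|\le10$ for $1\le j\le4$.

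For self-adjoint $c\in\mathcal M$, the point $z+sGc$ lies in $\mathcal C$ when $|s|$ is small. The second order condition is
$$\langle\tilde\chi(X,Y)G^2c,G^2c\rangle\le2\|Gc\|_2^2.$$
By (2.3) and density,
$$\langle G\chi(X-n,Y-n)G\xi,\xi\rangle\le(2+\pi)\|\xi\|_2^2$$
for all self-adjoint $\xi\in L^2(\mathcal M)$. The operator on the left commutes with $\xi\mapsto\xi^*$, so the inequality holds for all $\xi$. ♡

*Proof of Theorem 1.1,* a) ⇒ c). If $\delta(x)=0$, use the spectral theorem and take $h=0$. Otherwise, multiplying $x$ and $\delta$ by positive scalars, we may assume $\|\delta(x)\|=1$ and $\varepsilon=5$.

Take $y$ from Lemma 2.3 with $T=T_0$. By Theorem 2.2, its spectrum has distance at least $T_0$ from $\mathbb Z$. Fix a smooth $\varphi$ with periodic derivative, equal to $n$ on each interval $[n+T_0,n+1-T_0]$, and put $x'=\varphi(y)$. Then $x'$ has integer spectrum and $\|x-x'\|\le5$. By (1.1), $\delta(x')$ belongs to $A$ and is bounded by an absolute constant.

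Let $d(r)=e^{irx'}\delta(x')e^{-irx'}$. Applying $\delta$ to $e^{2\pi ix'}=1$ gives $\int_0^{2\pi}d(r)\,dr=0$. Put
$$h=\frac1{2\pi}\int_0^{2\pi}r\,d(r)\,dr\in A.$$
Then $\|h\|\le\pi\|\delta(x')\|$, and integration by parts gives $i[x',h]=\delta(x')$. ♡

## §3. Approximate Null Vectors.

Throughout §§3–5 we assume that $y$ is $T$-stable and that
$$e=1_{[-T,T]}(y)\ne0.$$
We shall reach a contradiction when $T$ is below an absolute constant. The symbols $\lesssim$, $\gtrsim$ and $O(\cdot)$ refer to absolute constants. The symbol $o(Q)$ denotes a quantity bounded by $Q$ times a function of $T$ alone which tends to $0$ with $T$. We put $\dot y=\delta(y)$ and $\Theta=\log(1/T)$.

We work in the Hilbert space $\mathfrak K=L^2(\mathbb R^2;L^2(\mathcal M))$, on which $U_t$ and the left and right multiplications act pointwise. Writing $\chi$ for $\chi(X,Y)$, stability gives
$$\|\chi^{1/2}V\|\lesssim\|(1-\delta^2)V\|\tag{3.1}$$
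for every $V\in\mathfrak K$ in the domain of $\delta^2$.

Let $X_t$ and $Y_t$ be the left and right multiplications by $y_t$. They have four strongly continuous derivatives in $t$, all of norm at most $10$. We need the divided differences
$$B(s,t)=\int_0^1\dot X_{(1-r)s+rt}\,dr,\qquad B_2(s,t)=\iint_{r,r'\ge0,\ r+r'\le1}\ddot X_{rs+r't}\,dr\,dr'.$$
They satisfy $X_t-X_s=(t-s)B(s,t)$ and Newton's formula
$$X=X_s-sB(s,t)+st\,B_2(s,t).\tag{3.2}$$

**Time Averages:** For $\psi\in\mathfrak K$ and a scalar or operator valued function $f$, put $\psi[f]=\int f(t)U_t\psi\,dt$. Define
$$\|\psi\|_*=\sup\{\|\psi[f]\|:f\in L^2([-4,4])\text{ scalar},\ \|f\|_2\le1\}.$$

**Lemma 3.1.** *Let $f,f_1,f_2$ be real $L^2$ functions supported in a closed interval $I\subset[-4,4]$.*

i) *If $Z$ is an operator function of class $C^1$ on $I$ in the strong topology, then*
$$\|\psi[fZ]\|\le\big(\sup_I\|Z\|+|I|\sup_I\|Z'\|\big)\|f\|_2\|\psi\|_*.$$

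ii) *If $Z,\partial_sZ,\partial_tZ,\partial_s\partial_tZ$ are strongly continuous on $I\times I$ with norms at most $m$, then*
$$\Big|\iint f_1(s)f_2(t)\langle Z(s,t)U_t\psi,U_s\psi\rangle\,ds\,dt\Big|\lesssim m\|f_1\|_2\|f_2\|_2\|\psi\|_*^2.$$

*Proof.* If $t_0$ is the left end of $I$, then
$$\psi[fZ]=Z(t_0)\psi[f]+\int_IZ'(r)\,\psi[f1_{(r,\infty)}]\,dr.$$
This gives i). The same expansion in each of the two variables gives ii). ♡

**Construction of the Vectors:** For $\eta>0$ and $a\in\mathcal M$, set
$$p_\lambda=e\,1_{[\lambda,\lambda+\eta]}(y),\qquad K_t(a)=\frac1\eta\int p_\lambda\,a\,\alpha_t(p_\lambda)\,d\lambda,\qquad N=\int_{-1}^1\|K_t(1)\|_2^2\,dt.$$
Since $K_0(1)=e$, we have $N>0$. To each $v\in e\mathcal Me$ we associate the vector $\psi_v\in\mathfrak K$ given by
$$\psi_v(\lambda,\mu)=\eta^{-1}N^{-1/2}\,p_\lambda\,v\,p_\mu.$$
The estimates of this section and the next are uniform in $\eta$.

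**Lemma 3.2.** i) *For $a,b\in\mathcal M$ with $b=b^*$,*
$$\langle a(U_t\psi_v)b,\psi_v\rangle=N^{-1}\tau\big(v^*K_t(a)\,v_t\,K_t(b)^*\big).\tag{3.3}$$

ii) *If $\|v\|\le1$, then $\|\psi_v\|_*\le3$ and $\|X\psi_v\|_*,\|Y\psi_v\|_*\le3T$.*

iii) *The values of $\psi_e$ are positive operators, and $\int_{-1}^1\langle U_t\psi_e,\psi_e\rangle\,dt=1$.*

*Proof.* To obtain i), integrate $\tau(p_\mu v^*p_\lambda\,a\,\alpha_t(p_\lambda vp_\mu)\,b)$ in $\lambda$ and $\mu$. Statement iii) follows from i) and the commutativity of the $p_\lambda$.

By i) we have $\int_{-1}^1|\langle U_t\psi_v,\psi_v\rangle|\,dt\le\|v\|^2$. Young's inequality then gives $\|\psi_v[f]\|\le\|v\|\|f\|_2$ for $f$ supported in an interval of length one. Hence $\|\psi_v\|_*\le\sqrt8\,\|v\|$. Finally $X\psi_v=\psi_{yv}$ and $Y\psi_v=\psi_{vy}$, and $\|yv\|,\|vy\|\le T\|v\|$. ♡

Let $\psi=\psi_v$ with $\|v\|\le1$. From $U_tX=X_tU_t$ we get
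$$X\psi[f]=(X\psi)[f]-\psi[tf(t)B(0,t)].\tag{3.4}$$
If $f$ is supported in $[-\ell,\ell]$ with $\ell\le1$, then Lemma 3.1 i), applied to $B(0,t)-B(0,0)$, yields
$$X\psi[f]=-\dot y\,\psi[tf]+O\big(T\|f\|_2+\ell\|tf\|_2\big).\tag{3.5}$$

Fix once and for all a smooth function $0\le\zeta\le1$, equal to $1$ on $[-1/4,1/4]$ and supported in $[-1/2,1/2]$. Put
$$g(t)=\frac{\zeta(t)}t\,1_{\{|t|\ge T\}},\qquad\xi_v=\psi_v[g].$$
Note that $\|g\|_2^2\le2/T$.

**Lemma 3.3.** *For every contraction $v\in e\mathcal Me$,*
$$\langle X\xi_v,F(X)\xi_v\rangle-\langle X\xi_v,F(Y)\xi_v\rangle=O(1).$$

*Proof.* Write $\psi=\psi_v$ and $\xi=\xi_v$. Since $F(X)-F(Y)=\chi\cdot(X-Y)$, it suffices to bound $\chi^{1/2}X\xi$ and $\chi^{1/2}Y\xi$. The two cases are symmetric.

We have $tg=\zeta-1_{(-T,T)}$. By (3.4) and Lemmas 3.1 and 3.2,
$$X\xi=-V+O(T^{1/2}),\qquad V=\psi[\zeta(t)B(0,t)].$$
By (2.2), the error contributes $O(1)$ to $\chi^{1/2}X\xi$. Moreover,
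$$U_sV=\int\zeta(t-s)B(s,t)U_t\psi\,dt.$$
Differentiating twice at $s=0$ gives $(1-\delta^2)V=\psi[Z]$, where
$$Z(t)=(1-\partial_s^2)\big(\zeta(t-s)B(s,t)\big)\big|_{s=0}.$$
The function $Z$ is supported in $[-1/2,1/2]$. Both $Z$ and $Z'$ are $O(1)$, since they involve only the first four derivatives of $X_t$. By Lemma 3.1 i) and (3.1), $\|\chi^{1/2}V\|\lesssim1$. ♡

## §4. The Logarithmic Lower Bound.

The first term in Lemma 3.3 is non-negative for every $v$, because $\lambda F(\lambda)\ge0$. We now show that it is large for $v=e$.

**Lemma 4.1.** *If $T$ is sufficiently small, then $\langle X\xi_e,F(X)\xi_e\rangle\gtrsim\Theta$.*

*Proof.* Write $\psi=\psi_e$ and $\xi=\xi_e$. Call a vector of $\mathfrak K$ positive if its values are positive. The vector $\psi[f]$ is positive for $f\ge0$, and two positive vectors have non-negative inner product.

For $r>0$ put
$$k=r^2(y^2+r^2)^{-1},\qquad q=1_{[-r,r]}(y),\qquad a=\dot yk\dot y.$$
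Since $\lambda F(\lambda)=\int_T^\infty\lambda^2(\lambda^2+r^2)^{-1}dr$, we have
$$\langle X\xi,F(X)\xi\rangle=\int_T^\infty r^{-2}\|k^{1/2}X\xi\|^2\,dr.$$
It is therefore enough to prove
$$\|k^{1/2}X\xi\|^2\gtrsim r\qquad\text{for }T^{1/3}\le r\le T^{1/4}.\tag{4.1}$$
We fix such an $r$ and proceed in three steps.

*Step I: There is an absolute constant $\kappa\ge1$ such that, with $\ell=\kappa T$ and $w_0=\psi[t1_{[0,\ell]}]$,*
$$\|q\dot yw_0\|^2\gtrsim\ell^3.\tag{4.2}$$

For the moment let $\kappa\ge1$ be arbitrary and $T$ small in terms of $\kappa$. Put $V=\psi[\zeta(t/8)]$ and $\xi_0=\psi[1_{[0,\ell]}]$. By (3.1), both $\|V\|$ and $\|\chi^{1/2}V\|$ are $O(1)$. By Lemma 3.2 iii), $\langle\xi_0,V\rangle\ge\ell$. Formula (3.5) gives
$$X\xi_0=-\dot yw_0+O(T\ell^{1/2}+\ell^{5/2}).$$
In particular $\|X\xi_0\|\lesssim\ell^{3/2}$.

Put $\xi_1=q\xi_0q$. Since $\xi_0$ and $\xi_1$ are self-adjoint, we have
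$$\|\xi_0-\xi_1\|\le2r^{-1}\|X\xi_0\|=o(\ell),\qquad\|Y\xi_1\|=\|X\xi_1\|\le\|qX\xi_0\|.$$
Hence $|\langle\xi_1,V\rangle|\ge\ell/2$. The Cauchy–Schwarz inequality and (2.2) now give
$$\ell^2\lesssim\|\chi^{-1/2}\xi_1\|^2\le T\|\xi_1\|^2+2T^{-1}\|X\xi_1\|^2.$$
Consequently
$$\ell^2\le C_1\big(T\ell+T^{-1}\ell^5+T^{-1}\|q\dot yw_0\|^2\big),$$
with $C_1\ge1$ independent of $\kappa$. Take $\kappa=4C_1$. For small $T$, the first two terms on the right add up to at most $\ell^2/2$. This proves (4.2).

*Step II: With $w=\psi[1_{[0,r]}]$, we have*
$$\langle awa,w\rangle\gtrsim r.\tag{4.3}$$

For $0\le s\le r$ we have $\|y_{-s}-y\|\le10r$, and so $y_{-s}^2+r^2\le201(y^2+r^2)$. Taking inverses gives $k_{-s}\ge k/201\ge q/402$. Since $\|w_0\|\lesssim\ell^{3/2}$, (4.2) yields
$$\|a^{1/2}U_sw_0\|=\|k_{-s}^{1/2}\dot y_{-s}w_0\|\gtrsim\|q\dot yw_0\|-10r\|w_0\|\gtrsim\ell^{3/2}.$$
For a positive operator $c$ we have $\tau(ac^2)\le\|c^{1/2}ac^{1/2}\|_2\|c\|_2$. After integration over $\mathbb R^2$, this becomes $\langle ac,c\rangle^2\le\langle aca,c\rangle\|c\|^2$ for positive vectors $c$. Hence the vectors $w_j=U_{j\ell}w_0$ satisfy
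$$\langle aw_ja,w_j\rangle\gtrsim\ell^3,\qquad0\le j<\lfloor r/\ell\rfloor.$$
The vectors $w_j$ and $\ell w-\sum_jw_j$ are positive, and $c\mapsto aca$ preserves positivity. Therefore $\ell^2\langle awa,w\rangle\ge\sum_j\langle aw_ja,w_j\rangle$, which proves (4.3).

*Step III: Proof of* (4.1). Put $\theta=k\dot ywa$. Since $\|w\|\lesssim r^{1/2}$ and $\|yk\|\le r$, we have
$$\|\theta\|\le\|k^{-1/2}\theta\|\lesssim r^{1/2},\qquad\|X\theta\|\lesssim r^{3/2}.$$
Let $\rho=r^{3/4}$, and write $g=g_1+g_2$ with $g_1=g1_{[-\rho,\rho]}$. Then
$$|\langle X\psi[g_2],\theta\rangle|\le\|\psi[g_2]\|\,\|X\theta\|\lesssim\rho^{-1/2}r^{3/2}=o(r).$$
By (3.5),
$$X\psi[g_1]=-\dot y\,\psi[1_{[-\rho,\rho]}]+O(T^{1/2}+\rho^{3/2}),$$
and the error is $o(r^{1/2})$. It follows that
$$-\langle X\xi,\theta\rangle=\langle\psi[1_{[-\rho,\rho]}],awa\rangle+o(r).$$
By positivity and (4.3), the first term on the right is at least $\langle w,awa\rangle\gtrsim r$. Hence $r\lesssim\|k^{1/2}X\xi\|\,\|k^{-1/2}\theta\|$, which gives (4.1). ♡

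## §5. The Velocity Operator.

It remains to compute the second term of Lemma 3.3. We keep $T$ fixed and let $\eta\to0$.

Let $E$ be the trace preserving conditional expectation onto $\{y\}'\cap\mathcal M$, and set
$$u=eE(\dot y)\in e\mathcal Me.$$
We call $u$ the *velocity operator*. It is self-adjoint and $\|u\|\le10$. Functions of $u$ are taken in $e\mathcal Me$. We denote by $\tau_e=\tau/\tau(e)$ the tracial state of $e\mathcal Me$, and by $a\mapsto a^\natural$ its center valued trace. Finally, put $\Lambda(\lambda)=\max(1-|\lambda|,0)$, so that $\int\Lambda^2=2/3$.

**Lemma 5.1.** i) $u^\natural=0$.

ii) *If $\sigma\in\mathbb R$ and $a_\eta\to a$ in norm, then $K_{\eta\sigma}(a_\eta)\to eE(a)\Lambda(\sigma u)$ in $L^2(\mathcal M)$ as $\eta\to0$.*

*Proof.* i) Let $z$ be central. Since $z$ is invariant, we have $0=\tau(\delta(zy^n))=n\tau(zy^{n-1}\dot y)$ for all $n\ge1$. By normality, $\tau(zu)=\tau(ze\dot y)=0$. Every central element of $e\mathcal Me$ has the form $ze$, so $u^\natural=0$.

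ii) This is the usual first order perturbation argument. Joint functional calculus for $X$ and $Y_t$ gives
$$K_t(a)=\Lambda\big((X-Y_t)/\eta\big)(e\,a\,e_t).\tag{5.1}$$
Put $S_\eta=(X-Y_{\eta\sigma})/\eta$, and let $\dot Y$ be right multiplication by $\dot y$. Then $S_\eta-\eta^{-1}(X-Y)\to-\sigma\dot Y$ in norm. The expectation $E$ extends to the projection onto $\ker(X-Y)$. On this kernel, $S=-\sigma E\dot YE$ is right multiplication by $-\sigma E(\dot y)$.

Fix $\xi\in L^2(\mathcal M)$ and $z\notin\mathbb R$, and put $\xi_\eta=(S_\eta-z)^{-1}\xi$. These vectors are bounded and $(X-Y)\xi_\eta\to0$. Any weak cluster point $\xi_0$ therefore lies in the kernel and satisfies $(S-z)\xi_0=E\xi$. Thus $\xi_\eta\to(S-z)^{-1}E\xi$ weakly. The identity $\operatorname{Im}\langle\xi_\eta,\xi\rangle=\operatorname{Im}z\,\|\xi_\eta\|^2$ holds also for the limit, so the convergence is in norm.

By the Stone–Weierstrass theorem, $\varphi(S_\eta)\to\varphi(S)E$ strongly for all $\varphi\in C_0(\mathbb R)$. Take $\varphi=\Lambda$ and use (5.1). ♡

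By Lemma 5.1 ii) and Fatou's lemma,
$$\liminf_{\eta\to0}\frac N{\eta\tau(e)}\ge\int_{\mathbb R}\tau_e(\Lambda(\sigma u)^2)\,d\sigma=\tfrac23\tau_e(|u|^{-1})\in(0,\infty].$$
We can therefore fix a sequence $\eta\to0$ along which $\eta\tau(e)/N$ converges to a finite number $\gamma\ge0$. Then
$$\gamma\,\tau_e(|u|^{-1})\le\tfrac32\qquad\text{if }\gamma>0.\tag{5.2}$$
Define the self-adjoint element
$$b=-\int s\,g(s)^2\,eE(F(y_{-s}))\,ds\in e\mathcal Me,\qquad\|b\|\le\pi\Theta.$$
With $L=T^{-2}$, put
$$J(v)=\int_{-L}^L\tau_e\big(v^*u\Lambda(\sigma u)\,v\,\Lambda(\sigma u)b\big)\,d\sigma.$$

**Lemma 5.2.** *For every contraction $v\in e\mathcal Me$, we have, along the chosen sequence,*
$$\limsup_{\eta\to0}\big|\langle X\xi_v,F(Y)\xi_v\rangle-\gamma J(v)\big|\lesssim1.$$

*Proof.* Write $\psi=\psi_v$, and insert (3.2) into
$$\langle X\xi_v,F(Y)\xi_v\rangle=\iint g(s)g(t)\langle XF(Y)U_t\psi,U_s\psi\rangle\,ds\,dt.$$
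The term $X_s$ contributes $\langle F(Y)\xi_v,(X\psi)[g]\rangle=O(T\|g\|_2^2)=O(1)$. The term $stB_2(s,t)$ contributes $O(1)$ by Lemma 3.1 ii), since $\|tg\|_2\le1$.

In the remaining term we replace $t$ by $s+t$ and use (3.3). With $d(t)=(y_t-y)/t$, it becomes
$$-\frac1N\iint s\,g(s)g(s+t)\,\tau\big(v^*K_t(d(t))\,v_t\,K_t(F(y_{-s}))^*\big)\,ds\,dt.\tag{5.3}$$
The integrand vanishes unless $|s|\le1/2$ and $|t|\le1$.

We first show that the region $|t|>L\eta$ contributes $O(1)$. Since $K_t(y_t-y)=(Y_t-X)K_t(1)$, formula (5.1) gives
$$\|K_t(d(t))\|_2\le\frac\eta{|t|}\|K_t(1)\|_2.\tag{5.4}$$
Next let $f=F(y_{-s})$, so that $\|f\|\le\pi/2$ and, by (1.1), $\|\delta(f)\|\le10/T$. By (3.3), for every real $r$,
$$N^{-1}\|K_t(f)\|_2^2=\langle f_r(U_{r+t}\psi_e)f_r,U_r\psi_e\rangle\ge0.$$
We average over $0\le r\le1$, enlarge the domain of integration, and apply Lemma 3.1 ii):
$$\frac1N\int_{-1}^1\|K_t(f)\|_2^2\,dt\le\int_0^1\!\int_{-2}^2\langle f_r(U_t\psi_e)f_r,U_r\psi_e\rangle\,dt\,dr\lesssim T^{-1}.\tag{5.5}$$
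We have $|sg(s)g(s+t)|\le1/T$. By (5.4), (5.5) and the Cauchy–Schwarz inequality, the region $|t|>L\eta$ contributes $O(L^{-1}T^{-3/2})=O(1)$ to (5.3).

In the region $|t|\le L\eta$ we substitute $t=\eta\sigma$. As $\eta\to0$, we have $d(t)\to\dot y$ in norm, $v_t\to v$ strongly, and $g(s+t)\to g(s)$ for almost every $s$. By Lemma 5.1 ii) and dominated convergence, this part of (5.3) tends to $\gamma J(v)$. ♡

*Proof of Theorem 2.2.* Let $T$ be small. By Lemmas 3.3, 4.1 and 5.2, there are absolute constants $c_2,C_2>0$ such that
$$\gamma\operatorname{Re}J(e)\ge c_2\Theta-C_2,\tag{5.6}$$
$$\gamma\operatorname{Re}J(v)\ge-C_2\qquad\text{for every contraction }v\in e\mathcal Me.\tag{5.7}$$

Let $\mathcal B$ be the abelian von Neumann algebra generated by $u$ and the center of $e\mathcal Me$. Let $\beta$ be the trace preserving conditional expectation of $b$ onto $\mathcal B$. Then
$$J(e)=\int_{-L}^L\tau_e\big(u\Lambda(\sigma u)^2\beta\big)\,d\sigma\le\tfrac23\tau_e(|\beta|).$$
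Hence (5.6) gives $\gamma>0$ and $\gamma\tau_e(|\beta|)\gtrsim\Theta$. Replacing $(u,b)$ by $(-u,-b)$ does not change $J$, and it preserves (5.2) and $u^\natural=0$. We may therefore assume that the positive part of $\beta$ satisfies
$$\gamma\,\tau_e(\beta_+)\gtrsim\Theta.\tag{5.8}$$

Write $u=u_+-u_-$, and let $e_1$ and $e_2$ be the supports of $u_-$ and $\beta_+$. For a unitary $w\in e\mathcal Me$, inequality (5.7) with $v=e_1we_2$ reads
$$\gamma\operatorname{Re}\int_{-L}^L\tau_e\big(w^*u_-\Lambda(\sigma u)w\cdot e_2\Lambda(\sigma u)be_2\big)\,d\sigma\le C_2.$$
We now average over $w$. By the Dixmier approximation theorem, [KR, §8.3], convex combinations of inner automorphisms approximate the center valued trace in norm on any finite set. They therefore do so uniformly on the norm compact set $\{u_-\Lambda(\sigma u):|\sigma|\le L\}$. We obtain
$$\gamma\int_{-L}^L\tau_e\big((u_-\Lambda(\sigma u))^\natural\,\Lambda(\sigma u)\,\beta_+\big)\,d\sigma\le C_2.$$
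The integrand is non-negative, and $\Lambda(\sigma u)\ge1/2$ for $|\sigma|\le1/20$. With $m=(u_-)^\natural$, it follows that
$$\gamma\,\tau_e(m\beta_+)\lesssim1.\tag{5.9}$$

By Lemma 5.1 i), $m=\frac12|u|^\natural$. Jensen's inequality in $\mathcal B$ and (5.2) give
$$\gamma\,\tau_e(m^{-1})\le2\gamma\,\tau_e(|u|^{-1})\le3.$$
Combining this with (5.8), (5.9) and the Cauchy–Schwarz inequality, we get
$$\Theta^2\lesssim\big(\gamma\tau_e(\beta_+)\big)^2\le\gamma\tau_e(m\beta_+)\cdot\gamma\tau_e(m^{-1}\beta_+)\lesssim\|\beta\|\lesssim\Theta.$$
Thus $\Theta=\log(1/T)$ is bounded by an absolute constant. For smaller $T$ the assumption $e\ne0$ is impossible. This proves Theorem 2.2, and with it Theorem 1.1. ♡

**Remark 5.3.** If $\mathcal M$ is a matrix algebra, then $N$ is independent of $\eta$ for small $\eta$. Hence $\gamma=0$, and (5.6) is already a contradiction. So Lin's theorem itself needs only the vector $\psi_e$. The other vectors $\psi_v$ deal with a non-zero velocity, which occurs, for example, for the real part of a generator of an irrational rotation algebra.

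## §6. Concluding Remark.

Theorem 1.1 supplies the localization sought in [KtT], with no hypothesis on the Connes spectrum, outerness, separability or injectivity. For finite algebras, the only obstruction is the motion of the center.

The result is special to one parameter. Davidson, [Dv], constructed self-adjoint matrices which almost commute with normal matrices but are not near commuting pairs of that kind. In our proof the dimension enters through the divergence of $\int dr/r$ in Lemma 4.1.

**Toward Factors of Type III:** The last example of §1 shows that the theorem fails for an infinite semi-finite factor, because of an index. A factor of type III has no trace with which to define such an index. It also has none with which to define the functional of §2, and our argument does not cover this case.

**Question:** *Does $A$ have real rank zero for every flow on a σ-finite factor of type III, or at least for the modular automorphism group of a faithful normal state?*
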